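\documentclass[10pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\ov}{\overline}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{rem}{Remark}

\title{The optimal rate of approximate controllability\\ on groups of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Solovay--Kitaev theorem for the groups of all flows, of exact volume-preserving flows and of Hamiltonian flows on a closed manifold of dimension $n\ge2$. If a finite set generates a dense subgroup, then every smooth element is $\e$-approximated in $C^m$ by a word of length $\e^{-o(1)}$, and flows bounded in $C^r$ by words of length $\e^{-n/(r-m)-o(1)}$. This exponent is optimal. Moreover, density persists under perturbation of the generators. We deduce time bounds for approximately controllable systems, including $\dot x=f(x)+u(t)$ on the torus.
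\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n\ge2$. Compositions of the flows of a few vector fields can be dense in a whole group of diffeomorphisms of $M$. Agrachev and Kazandjian \cite{AK} showed that this happens for the system $\dot x=f(x)+u(t)$ on $\T^2$ and $\T^3$: for a dense class of divergence free trigonometric polynomials $f$, it approximates every volume-preserving flow. They also showed that the transfer time has no a priori bound. In this paper, we ask how fast the time, or the number of factors, has to grow with the accuracy.

The exponent of this growth turns out to be independent of the generators. We treat three groups together: the group of all flows, of exact volume-preserving flows and of Hamiltonian flows. We start with an arbitrary finite set $S$ that generates a $C^\infty$-dense subgroup of one of them, and we assume nothing else about $S$.

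Theorem~\ref{th:SK} states that every element of the group is within $\e$, in any norm $C^m$, of a word in $S$ of length $\e^{-o(1)}$.

Theorem~\ref{th:rate} concerns flows of vector fields that are only bounded in $C^r$. The length needed to approximate all of them is $\e^{-n/(r-m)+o(1)}$. Up to the term $o(1)$, this is the number of bits needed to describe such a flow with accuracy $\e$. So every dense finitely generated subgroup approximates with the best exponent that counting allows.

Theorem~\ref{th:open} states that finitely many open conditions force a subgroup to be dense. In particular, the set of tuples that generate a dense subgroup is open.

Finally, Theorem~\ref{th:control} gives the corresponding time bounds for linear in control systems and for the system $\dot x=f(x)+u(t)$. It also shows that their approximate controllability is stable under perturbation of the vector fields.

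The Solovay--Kitaev theorem \cite{Ki,DN} gives words of length polylogarithmic in $1/\e$ in $SU(d)$; see \cite{Ku} for perfect Lie groups. Its proof writes the error of an approximation as a commutator and approximates again. For diffeomorphisms this recursion does not close, because the error oscillates faster than the target and each commutator loses a derivative. We use three constructions to overcome this.
\begin{itemize}
\item[---] A vector field is a sum of images, under fixed diffeomorphisms, of fields of half its frequency (Lemma~\ref{lem:tree}).
\item[---] The derivative lost in a commutator is recovered by averaging over conjugations by elements built at earlier stages (Lemma~\ref{lem:smooth} and Proposition~\ref{prop:frames}).
\item[---] A flow localized at scale $\rho$ needs only $\rho^{-o(1)}$ letters, even when the group contains no contraction (Proposition~\ref{prop:bumps}).
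\end{itemize}

\begin{rem}
We do not determine the terms $o(1)$. The lower bound on the length of words is unconditional. The lower bound on the time of a control system is proved for trajectories whose derivatives stay polynomially bounded in $1/\e$, as those of our trajectories do.
\end{rem}

We end the introduction with earlier work. Controllability on groups of diffeomorphisms is studied in \cite{AC,AS20,AS22,AK,BT}. Finite systems of topological generators go back to Lukatskii; see \cite{JC} for an account, and \cite{JC,DeT} for two generating flows on homogeneous spaces and spheres. These results are qualitative. Rates are known for neural networks and neural differential equations \cite{Ya,RZ}, where the constructions use the special form of the layers. We know of no earlier rate for general generators. Iterated commutators, and the local vector fields obtained as their limits, are a classical tool for non-discrete groups of analytic diffeomorphisms \cite{Gh,LR,Re}. The estimate behind Lemma~\ref{lem:tree} is of the kind used for transfer operators \cite{FRS}. Lemma~\ref{lem:inverse} adapts the refocusing trick of \cite{SCHL}, and our lower bounds are entropy counts as in \cite{KT}.

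\section{Approximation by words in the group of diffeomorphisms}

\subsection{Main results}

We fix a Riemannian metric on $M$ and consider one of the following Lie algebras $\g$.
\begin{itemize}
\item[(D)] $\g=\mathrm{Vec}M$.
\item[(V)] $\g=\{X\mid i_X\omega\text{ is exact}\}$, where $\omega$ is a volume form.
\item[(H)] $\g=\{X\mid i_X\omega\text{ is exact}\}$, where $\omega$ is a symplectic form.
\end{itemize}
In the last two cases we write $X=B\beta$ if $i_X\omega=d\beta$, and we call $\beta$ a potential of $X$. In case (D), $B$ is the identity. The order of $B$ is denoted by $b\in\{0,1\}$.

Let $\G$ be the group of time-one maps of time-varying fields $V_t\in\g$, with the $C^\infty$-topology. Products are compositions of maps. A subset of $\G$ is \emph{bounded} if the fields $V_t$ can be taken in a bounded subset of $\g$. The $C^k$-norm is denoted by $\|\cdot\|_k$, and $\mathcal B_r\subset\G$ is the set of time-one maps of fields $V_t\in\g$ with $\|V_t\|_r\le1$.

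Let $d_k$ be the $C^k$-distance between maps, defined by an embedding of $M$ in a Euclidean space. Let $N_k(P)$ be the larger of the norms of the two operators $a\mapsto a\circ P^{\pm1}$ on $C^k(M)$. Then $N_k(PQ)\le N_k(P)N_k(Q)$.

\begin{definition}
A word in $S\subset\G$ is an expression $w=s_1\cdots s_\ell$ with $s_i\in S\cup S^{-1}$. Its length is $\ell(w)=\ell$, and its distortion of order $k$ is $D_k(w)=\max_iN_k(s_1\cdots s_i)$.
\end{definition}

\begin{theorem}\label{th:SK}
Let a finite set $S$ generate a dense subgroup of $\G$. Let $\mathcal K\subset\G$ be bounded, $m\in\N$ and $\eta>0$. If $\e$ is small enough, then for every $P\in\mathcal K$ there is a word $w$ in $S$ such that
$$
d_m(w,P)\le\e,\qquad \ell(w)\le\e^{-\eta},\qquad D_m(w)\le\e^{-\eta}.
$$
\end{theorem}

\begin{theorem}\label{th:rate}
Let a finite set $S$ generate a dense subgroup of $\G$, and let $r>m\ge0$ be integers. Let $L(\e)$ be the least $L$ such that every $P\in\mathcal B_r$ is within $d_m$-distance $\e$ of a word in $S$ of length at most $L$. Then
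$$
\lim_{\e\to0}\frac{\log L(\e)}{\log(1/\e)}=\frac n{r-m}.
$$
Moreover, for all $k$ and $\eta>0$ there is $C$ such that, for small $\e$, the words can be chosen with $\ell(w)\le\e^{-n/(r-m)-\eta}$ and $D_k(w)\le\e^{-C}$.
\end{theorem}

\begin{theorem}\label{th:open}
There are an integer $R$ and finitely many nonempty $C^R$-open subsets of $\G$ such that every subgroup of $\G$ that meets all of them is $C^\infty$-dense. Consequently:
\begin{itemize}
\item[(i)] every dense subgroup of $\G$ contains a finitely generated dense subgroup;
\item[(ii)] for every $p$, the $p$-tuples that generate a dense subgroup form an open subset of $\G^p$;
\item[(iii)] every $C^R$-dense subgroup of $\G$ is $C^\infty$-dense.
\end{itemize}
\end{theorem}

By (i), sets $S$ as in Theorems~\ref{th:SK} and \ref{th:rate} exist on every $M$. The rest of this section collects the tools common to all the proofs.

\subsection{Diffeomorphisms close to the identity}

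If $g$ is $C^1$-close to the identity, we write $g(x)=\exp_xv_g(x)$ and $|g|_k=\|v_g\|_k$. We use freely the interpolation inequalities and the tame estimates for compositions \cite{Ha}: while $N_1$ stays bounded, the $C^k$-norms of $gh$ and $g^{-1}$ are at most $C_k$ times one plus the sum of the $C^k$-norms of $g$ and $h$. Joining each $g_i$ to the identity by the path $\exp(tv_{g_i})$ and applying Gronwall's lemma, we get
\begin{equation}\label{eq:tame}
|g_1^{\pm1}\cdots g_N^{\pm1}|_k\le C_k\sum_i|g_i|_k\quad(k\ge1)\qquad\text{if }\sum_i|g_i|_1\text{ is small}.
\end{equation}
Taylor's formula gives the following estimates, when the norms of $g,g'$ that appear are small:
\begin{gather}
\|v_{gg'}-v_g-v_{g'}\|_k\le C_k|g|_{k+1}|g'|_{k+1},\qquad |e^{-v_g}g|_k\le C_k|g|_{k+1}^2,\label{eq:sum}\\
\|g_*V-V\|_k\le C_k|g|_{k+1}\|V\|_{k+1},\label{eq:push}\\
\|v_{g'^{-1}g^{-1}g'g}-[v_g,v_{g'}]\|_k\le C_k(|g|_{k+2}+|g'|_{k+2})^3.\label{eq:comm}
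\end{gather}

\begin{lemma}\label{lem:lin}
For every $k\ge1$ there is $C$ with the following property. Let $w=\prod_ih_ig_i^{\pm1}h_i^{-1}$, where $N_{k+3}(h_i)\le D$, and let $\sigma=\sum_i|g_i|_{k+1}$. If $CD^C\sigma\le1$, then
$$
|w|_k\le CD^C\sigma,\qquad \Big\|v_w-\sum_i\pm h_{i*}v_{g_i}\Big\|_k\le CD^C\sigma^2.
$$
\end{lemma}

\begin{proof}
Expanding $h(\exp v_g)$ to second order in $v_g$ gives $\|v_{hgh^{-1}}-h_*v_g\|_{k+1}\le CD^C|g|_{k+1}^2$. By \eqref{eq:tame}, all partial products have size $O(D^C\sigma)$ in $C^{k+1}$. It remains to apply \eqref{eq:sum} to one factor at a time.
\end{proof}

We will often replace the factors of a product by approximations. If $u_i=g_1\cdots g_i$, then
\begin{equation}\label{eq:subst}
(g_1e_1)\cdots(g_Ne_N)=\Big(\prod_iu_ie_iu_i^{-1}\Big)u_N.
\end{equation}
So, if $N_{k+3}(u_i)\le D$, each partial product changes by a factor of size at most $CD^C\sum|e_i|_{k+1}$ in $C^k$. We call this \emph{substitution}. In the same way, the errors $d_k(w,P)$, $|w^{-1}P|_k$ and $|wP^{-1}|_k$, when small, are comparable up to a power of $N_{k+3}(P)$.

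If $g\in\G$ is close to the identity, there is a field $\hat v_g\in\g$ such that
\begin{equation}\label{eq:exact}
\|\hat v_g-v_g\|_k\le C_k|g|_{k+1}^2 .
\end{equation}
In case (D) take $\hat v_g=v_g$. Otherwise, let $W_t$ generate the path $g_t=\exp(tv_g)$, and define $\hat v_g$ by $i_{\hat v_g}\omega=\int_0^1g_t^*i_{W_t}\omega\,dt$. This form is closed because $g^*\omega=\omega$. Its class is small and belongs to the flux group of $\omega$. That group is discrete (see \cite{Ba} in case (V) and \cite{On} in case (H)), so the class is zero.

\subsection{The action on vector fields}

Let $X_1,\dots,X_q\in\g$ span every tangent space, and let $\chi$ be a smooth probability density supported in $(0,1)^q$. For fields $Y_1,\dots,Y_q$ and $\rho>0$, we set
\begin{equation}\label{eq:Sigma}
\Phi_u=e^{\rho u_1Y_1}\cdots e^{\rho u_qY_q},\qquad \Sigma V=\int\chi(u)\,\Phi_{u*}V\,du.
\end{equation}

\begin{lemma}\label{lem:aver}
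There is $\kappa_0>0$ such that, if $\rho\le\kappa_0$, $\|Y_i-X_i\|_1\le\kappa_0$ and $\rho\|Y_i\|_{k+3}\le1$, then $\|\Sigma V\|_k\le C_k\rho^{-C_k}\|V\|_0$.
\end{lemma}

\begin{proof}
The map $\Psi(u,x)=\Phi_u^{-1}(x)$ is bounded in $C^{k+3}$, and $\p_{u_i}\Psi=-\rho(X_i+O(\kappa_0))$ in local coordinates. Hence $\p_x\Psi=(\p_u\Psi)\,c$ for a matrix $c(u,x)$ with $\|c\|_{k+2}\le C\rho^{-C}$. In the integral of $\chi\,(\p_x\Psi)^{-1}\,V\circ\Psi$, an $x$-derivative that falls on $V\circ\Psi$ can therefore be replaced by $u$-derivatives and integrated by parts. We do this $k$ times.
\end{proof}

\begin{lemma}\label{lem:irr}
Let $W\ne0$ belong to the $C^r$-closure of $\g$. Then the $C^r$-closure of $\mathrm{span}\{g_*W\mid g\in\G\}$ contains $\g$.
\end{lemma}

\begin{proof}
Let $I$ be the intersection of this closure with $\g$. It is closed and $\G$-invariant, so it is an ideal. It contains $\Sigma W$ for $Y_i=X_i$, which is nonzero for small $\rho$. Since $\G$ is transitive on nonzero tangent vectors, $I$ spans every tangent space.

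Let $\xi$ be a continuous functional on $\g$ that vanishes on $I$, and let $\phi=\xi\circ B$. Since $[Z,B\beta]=B\mathcal L_Z\beta$, we have $\mathcal L_Z\phi=0$ for all $Z\in I$. So the distribution $\phi$ is smooth. In case (H), which includes (V) for $n=2$, it is a constant multiple of the volume. It vanishes on $\beta=1$, so $\phi=0$.

In the remaining cases, $\phi$ is a density-valued $1$-form, or a $2$-form with $n\ge3$. Take coordinates centered at a point, with $\omega$ constant in case (V). Let $\alpha\neq0$ be a linear form and $w\in\ker\alpha$. Choose $Y\in\g$ equal to $\alpha(x)^2w$ near $0$, and $Z\in I$ with $\alpha(Z(0))=1/2$. Then $[Z,Y]=\alpha(x)w+O(|x|^2)$ belongs to $I$, so $\alpha\wedge i_w\phi(0)=0$. As $\alpha$ and $w$ are arbitrary, $\phi(0)=0$. Thus $\xi=0$, and $I=\g$.
\end{proof}

We identify fields with forms by $X\mapsto i_X\omega$, or by the metric in case (D). Let $\Delta$ be the Hodge Laplacian, $\Lambda=(1+\Delta)^{1/2}$ and $\|Y\|_{H^s}=\|\Lambda^sY\|_{L^2}$. Let $\g^s$ be the closure of $\g$ in $H^s$. The orthogonal projection $\Pi$ onto $\g^0$ is a pseudodifferential operator of order zero that commutes with $\Lambda$. For a multi-index $I=(i_1,\dots,i_j)$ we write $|I|=j$ and $g_I=g_{i_1}\cdots g_{i_j}$.

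\begin{lemma}\label{lem:tree}
There are $g_1,\dots,g_K\in\G$ and constants $s_0,C_0,L_0,L_1,\dots$ such that, for every integer $s\ge s_0$, there are $Z_1,\dots,Z_p\in\g$ and $C$ with the following property. Let $g_i'\in\G$ be close enough to $g_i$ in $C^{s+1}$, and let $Z_l'\in\g^s$ be close enough to $Z_l$ in $H^s$. Then for all $Y\in\g$ and $j\ge1$,
\begin{equation}\label{eq:tree}
Y=\sum_{|I|<j}\sum_{l=1}^pc_{I,l}\,g'_{I*}Z'_l+R_j,
\end{equation}
where
$$
|c_{I,l}|\le C\|Y\|_{H^s},\qquad \|R_j\|_m\le C(L_m2^{-s})^j\|Y\|_{H^s}\quad\text{for }m\le s-n.
$$
If $g_i'=g_i$ and $Z'_l=Z_l$, then also $|c_{I,l}|\le C_0^{|I|}\|Y\|_{L^2}$.
\end{lemma}

\begin{proof}
For every covector $\xi\ne0$ there is $g\in\G$ with $|g^*\xi|<|\xi|/2$. By compactness, there are $g_1,\dots,g_K\in\G$ and pseudodifferential operators $\psi_i$ of order zero such that $\sum\psi_i=1$ and the principal symbol of $\psi_i$ is scalar, lies in $[0,1]$ and is supported where $|g_i^*\xi|\le|\xi|/2$. Let $C_0$ bound the $L^2$-norms of $g_i^*$ and $g_i^*\Pi\psi_i$. We have
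$$
\Lambda^sg_i^*\Pi\psi_i\Lambda^{-s}=g_i^*\circ\big((g_{i*}\Lambda^sg_i^*)\,\Pi\psi_i\Lambda^{-s}\big).
$$
The operator $g_{i*}\Lambda^sg_i^*$ has principal symbol $|g_i^*\xi|^s$. So the second factor has order zero and a principal symbol of norm at most $2^{-s}$. Hence, on $H^s$, the operator $g_i^*\Pi\psi_i$ is the sum of a compact operator and an operator of norm at most $2C_02^{-s}$.

Let $Z_1,Z_2,\dots$ be an $L^2$-orthonormal basis of eigenfields of $\Delta$ in $\g$, and let $EY=\sum_{l\le p}\langle Y,Z_l\rangle Z_l$. For large $p$, the norm of $g_i^*\Pi\psi_i(1-E)$ on $\g^s$ is at most $3C_02^{-s}$. We set
$$
E'Y=\sum_{l\le p}\langle Y,Z_l\rangle Z_l',\qquad T_i=g_i'^*\Pi\psi_i(1-E').
$$
If the primed data are close enough, then $E'-E$ is small and $(g_i^{-1}g_i')^*$ has norm at most $2$ on $H^s$. So $T_i$ maps $\g^s$ to itself with norm at most $8C_02^{-s}$, which is less than $1$ for $s\ge s_0$. By construction,
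$$
Y=E'Y+\sum_ig'_{i*}T_iY,\qquad Y\in\g^s.
$$
Iterating $j$ times gives \eqref{eq:tree}, with $c_{I,l}=\langle T_IY,Z_l\rangle$ and $R_j=\sum_{|I|=j}g'_{I*}T_IY$, where $T_I=T_{i_{|I|}}\cdots T_{i_1}$. The norm of $g'_{i*}$ on $C^m$ is bounded independently of $s$, and $H^s\subset C^m$. The estimates follow.
\end{proof}

\section{Time of approximation for control systems}

We consider two kinds of systems. The first is linear in control,
\begin{equation}\label{sys:lin}
\dot x=\sum_{j=1}^Ju_j(t)F_j(x),\qquad x\in M,\quad |u(t)|\le1,
\end{equation}
where the smooth fields $F_j$ preserve $\omega$ in cases (V) and (H). The second is the affine system of \cite{AK},
\begin{equation}\label{sys:aff}
\dot x=f(x)+u(t),\qquad x\in\T^n,\quad u(t)\in\R^n,
\end{equation}
where $f$ is smooth and divergence free; here we are in case (V). Controls are measurable and locally bounded, and the flow is denoted by $P_t^{u(\cdot)}$. Let $\ov{\mathcal A}$ be the $C^\infty$-closure of the set of all $P^{u(\cdot)}_t$, $t\ge0$.

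\begin{theorem}\label{th:control}
Assume that $\G\subset\ov{\mathcal A}$ for system \eqref{sys:lin} or \eqref{sys:aff}. Let $r>m\ge0$ be integers and $\eta>0$.
\begin{itemize}
\item[(i)] Let $P\in\G$. For small $\e$, there are a control and a time $T\le\e^{-\eta}$ such that $d_m(P_T^{u(\cdot)},P)\le\e$.
\item[(ii)] There is $C$ such that, for small $\e$ and every $P\in\mathcal B_r$, there are a control and a time $T\le\e^{-n/(r-m)-\eta}$ such that
\begin{equation}\label{eq:goal}
d_m(P_T^{u(\cdot)},P)\le\e,\qquad\sup_{t\le T}N_{m+4}(P_t^{u(\cdot)})\le\e^{-C}.
\end{equation}
\item[(iii)] For every $C$ and small $\e$, there is $P\in\mathcal B_r$ for which \eqref{eq:goal} implies $T\ge\e^{-n/(r-m)+\eta}$.
\item[(iv)] The inclusion $\G\subset\ov{\mathcal A}$ holds for all systems of the same kind with nearby fields $F_j$ or $f$.
\end{itemize}
\end{theorem}

\begin{rem}
On the torus, a volume-preserving flow is the product of a translation and a flow in $\G$, and translations take arbitrarily short time. So (i) and (ii) extend to all volume-preserving flows for system \eqref{sys:aff}. By \cite[Th.~4]{AK}, the assumption holds for $n=2,3$ if $f$ is a trigonometric polynomial of zero mean whose modes generate $\Z^n$ and whose values span $\R^n$. ABC flows with three nonzero coefficients are an example.
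\end{rem}

\section{Proof of Theorem~\ref{th:control}}

We first deal with the absence of time reversal in \eqref{sys:aff}. A \emph{positive word} is a product of translations $R_\theta$ and maps $e^{tf}$, $0\le t\le1$. Its time is the sum of the numbers $t$. The control $u=\theta/\sigma$, applied during time $\sigma$, produces $R_\theta$ up to $O(\sigma)$ in every $C^k$. So the system realizes a positive word with arbitrary accuracy and arbitrarily small additional time.

\begin{lemma}\label{lem:inverse}
Let $t_0>0$, $A>0$ and $k\in\N$. For every large integer $N$, there is a positive word of time at most $N$, with distortion $D_k$ bounded independently of $N$, that is within $N^{-A}$ of $e^{-t_0f}$ in $C^k$.
\end{lemma}

\begin{proof}
Choose $i_0$ with $(3/2)^{i_0}\ge A+2$. Let $\nu=\lceil N^{1/(4ni_0)}\rceil$ and $\Theta=\{\theta\in\T^n\mid\nu\theta=0\}$. We define
$$
Q_0=e^{t_0f/N},\qquad Q_{i+1}=\Big(\prod_{\theta\in\Theta}R_\theta Q_iR_{-\theta}\Big)R_{-\nu^n\bar v_i},
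$$
where the factor with $\theta=0$ comes first and $\bar v_i$ is the mean of $v_{Q_i}$.

Suppose that $|Q_i|_l=O(N^{-a})$ for all $l$, with $a\ge1$. The field $\sum_\theta R_{\theta*}v_{Q_i}-\nu^n\bar v_i$ retains only the nonzero modes of $v_{Q_i}$ that lie in $\nu\Z^n$, multiplied by $\nu^n$. So all its norms decay faster than any power of $N$. By Lemma~\ref{lem:lin}, $|Q_{i+1}|_l=O(\nu^{2n}N^{-2a})=O(N^{-3a/2})$ for all $l$.

Thus $|Q_{i_0}|_l=O(N^{-A-2})$. Moreover, $Q_{i_0}=e^{t_0f/N}w$, where $w$ is a positive word of time $O(N^{-3/4})$ whose partial products are close to translations. By substitution, $w^N$ is the required word.
\end{proof}

Let $G$ be the group generated by the flows of the $F_j$, or by the flow of $f$ and the translations. Piecewise constant controls, Trotter's formula and Lemma~\ref{lem:inverse} show that $\ov{\mathcal A}=\ov G$. The group $\G$ is perfect and contains $[G,G]$, by theorems of Thurston and Banyaga \cite{Ba}. Hence $[G,G]$ is dense in $\G$. We choose one of its elements in each open set of Theorem~\ref{th:open}. They form a finite set $S$ that generates a dense subgroup. They are finite products of flows, so they remain in these open sets when the fields are perturbed. This proves (iv).

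For system \eqref{sys:lin}, each letter of $S\cup S^{-1}$ is realized in bounded time, and (i), (ii) follow from Theorems~\ref{th:SK} and \ref{th:rate}. For system \eqref{sys:aff}, we take the words given by these theorems, with distortion of order $m+7$ polynomial in $1/\e$. By substitution, it suffices to approximate each backward flow in them within a fixed power of $\e$. By Lemma~\ref{lem:inverse} with large $A$, this multiplies the time by an arbitrarily small power of $1/\e$.

To prove (iii), assume that \eqref{eq:goal} holds with $T\le T_0\le\e^{-n/(r-m)}$ for all $P\in\mathcal B_r$. The flows of the system over times at most $1$ are bounded in every $C^l$, together with their inverses. For \eqref{sys:aff}, this is because such a flow is a translation composed with the flow of a time-varying translate of $f$. A bounded subset of $C^l$ has a $\delta$-net in $C^k$ with at most $\exp(C\delta^{-n/(l-k)})$ elements \cite{KT}. So, for any fixed $A$ and small $\e$, these flows have an $\e^A$-net in $C^{m+2}$ with at most $\exp(\e^{-\eta/2})$ elements.

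Cut each trajectory into pieces of duration at most $1$ and substitute elements of the net, with $A$ large. We obtain a $2\e$-net for $\mathcal B_r$ with at most $\exp((T_0+1)\e^{-\eta/2})$ elements. By Section~\ref{ss:lower}, $(T_0+1)\e^{-\eta/2}\ge c\e^{-n/(r-m)}$. \qed

\section{Proof of Theorem~\ref{th:rate}}

In this section we use Theorem~\ref{th:SK}. Local coordinates are taken, up to a translation, from a fixed finite atlas in which $\omega$ is the standard constant form.

\subsection{The lower bound}\label{ss:lower}

Fix a field $Y\ne0$ on $\R^n$ with a potential supported in the unit ball. In one chart, take at least $c\rho^{-n}$ disjoint balls of radius $\rho$, with centers $x_i$. If $c'$ is small, the time-one map of any sum of distinct fields $c'\rho^rY((x-x_i)/\rho)$ belongs to $\mathcal B_r$. Two such maps are at $d_m$-distance at least $c''\rho^{r-m}$. Take $\rho^{r-m}=5\e/c''$. Then every $2\e$-net for $\mathcal B_r$ has at least $\exp(c\e^{-n/(r-m)})$ elements, with a new constant $c>0$. There are at most $(2\#S+1)^L$ words of length at most $L$. Therefore $L(\e)\ge c\e^{-n/(r-m)}/\log(2\#S+1)$.

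\subsection{The cost of a family}

We consider families of diffeomorphisms that depend on a parameter $\lambda\to\infty$, and possibly on other parameters, in which all estimates are uniform. A family is \emph{moderate} if, for every $k$, the number $N_k$ is bounded on it by a power of $\lambda$.

\begin{definition}
A moderate family has cost at most $c\ge0$ if, for all $A,k$ and $\eta>0$, there is $C$ such that for large $\lambda$ each member $P$ admits a word $w$ in $S$ with
$$
d_k(w,P)\le\lambda^{-A},\qquad\ell(w)\le\lambda^{c+\eta},\qquad D_k(w)\le\lambda^C.
$$
The cost of a family of fields $Y$ is that of the maps $e^{tY}$, $|t|\le1$.
\end{definition}

Bounded sets have cost $0$ by Theorem~\ref{th:SK}. By substitution, products of $O(\lambda^a)$ members of a family of cost at most $c$ have cost at most $a+c$, provided that their partial products are moderate. In particular, products of $O(\log\lambda)$ elements of a bounded set have cost $0$, and conjugation by them does not increase the cost.

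Let $1\ge\rho\ge\lambda^{-C}$. A family of fields is \emph{$\rho$-bounded} if they have potentials with $\|\beta\|_k\le C_k\rho^{1+b-k}$ for all $k$. This means that the potentials are bounded with all derivatives after lengths are multiplied by $1/\rho$ and $\omega$ is rescaled accordingly. The flows of such fields are moderate. Their brackets are $\rho$-bounded, since $[Y,B\beta]=B\mathcal L_Y\beta$.

We need three classical formulas. For every $p$, up to an error of order $p$ in $h$:
\begin{itemize}
\item[(a)] $e^{h(Y_1+\dots+Y_N)}$ is a product of at most $C_pN$ maps $e^{c_ihY_{j_i}}$, with $|c_i|\le C_p$ \cite{Su};
\item[(b)] $e^{h^2[Y_1,Y_2]}$ is a product of at most $C_p$ such maps \cite{CW};
\item[(c)] the flow of a time-varying field over an interval of length $h$ is $e^{hZ}$, where $Z$ is the truncated Magnus series, a finite sum of averages of iterated brackets \cite{AG}.
\end{itemize}
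These are identities between truncated series. By Taylor's formula, the errors in $C^k$ are $O((Nh)^p)$ in (a) and $O(h^p)$ in (b), (c). The constants depend only on local bounds for finitely many derivatives of the fields and of the metric. So they are uniform for $\rho$-bounded fields in the rescaled metric.

\begin{lemma}\label{lem:ops}
Let a $\rho$-bounded family of fields have cost at most $c$. Then brackets of two members have cost at most $c$. A $\rho$-bounded family of sums of at most $\lambda^a$ members has cost at most $c+2a$.
\end{lemma}

\begin{proof}
For a sum of $N$ members, apply (a) on $O(1/h)$ consecutive intervals, with $h$ of order $\lambda^{-\eta}/N$. For a bracket, apply (b) on $O(1/h^2)$ intervals, with $h$ of order $\lambda^{-\eta}$. There are $O(N^2\lambda^\eta)$ or $O(\lambda^{2\eta})$ factors. If $p$ is large, substitution shows that the total error is at most $\lambda^{-A}$ in $C^k$ and that the partial products are polynomially bounded. Finally, $\eta$ is arbitrary.
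\end{proof}

\subsection{Localized flows}

A \emph{bump of scale $\rho$} is a $\rho$-bounded field whose potential is supported in a ball of radius $O(\rho)$.

\begin{prop}\label{prop:bumps}
Every family of bumps with scales in $[\lambda^{-1},1]$ has cost $0$.
\end{prop}

\begin{proof}
For $a>0$, let $c(a)$ be the least $c$ such that every family of bumps with scales in $[\lambda^{-a},1]$ has cost at most $c$. Replacing $\lambda$ by $\lambda^a$ shows that $c(a)=a\,c(1)$. So it suffices to prove that $c(1)<\infty$ and $c(3/2)\le c(1)$.

\medskip\noindent\textbf{1. The cost is finite.}
Let $Y$ be a bump of scale at least $1/\lambda$. Then $\|Y\|_{L^2}=O(1)$ and $\|Y\|_{H^s}=O(\lambda^s)$. Apply Lemma~\ref{lem:tree} with the unprimed data and $j=\lceil2\log_2\lambda\rceil$. We get $\|R_j\|_k=O(\lambda^{2\log_2L_k-s})$, which is below any prescribed power of $1/\lambda$ for large $s$. So it suffices to approximate the flow of $Y-R_j$.

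If $L$ exceeds $1$ and the Lipschitz constants of the $g_i^{\pm1}$, the chain rule bounds the $C^l$-norm of $g_I^{\pm1}$ by $C_lL^{l|I|}$. Hence the sum in \eqref{eq:tree} has $O(\lambda^C)$ terms, their coefficients are $O(\lambda^C)$, and their $C^l$-norms are $O(\lambda^{C(l+1)})$. Here the exponent $C$ does not depend on $l$ or $s$. Multiply lengths by $\lambda^C$ and apply (a) with $h$ of order $\lambda^{-3C-1}$. The error in one step is $O(\lambda^{-p})$. For large $p$, this approximates $e^{tY}$ with the prescribed accuracy by a product of $O(\lambda^{4C+1})$ factors, with polynomially bounded partial products. Each factor has the form $g_Ie^{t'Z_l}g_I^{-1}$ with $|t'|\le1$, so it has cost $0$. Thus $c(1)\le4C+1$.

\medskip\noindent\textbf{2. Thin shears.}
Let $\rho_0=\lambda^{-1}$ and $\lambda^{-3/2}\le\rho\le\rho_0$, and put $u=\log(\rho_0/\rho)$. We center the coordinates at the bump. Let $\mathsf a$ be a fixed diagonalizable matrix with eigenvalues in $\{-1,0,1\}$, whose flow preserves $\omega$ in cases (V), (H). Let $X\in\g$ equal $\mathsf ax$ on a fixed neighborhood of the origin. Since $\rho_0e^u\to0$, the map $e^{uX}$ coincides with $U=e^{u\mathsf a}$ on balls of radius $O(\rho_0)$. It is a product of $O(\log\lambda)$ elements of a bounded set. So the image under $U$ of a bump of scale $\rho_0$ has cost at most $c(1)$. In case (D), the choice $\mathsf a=-\mathrm{Id}$ finishes the proof.

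In cases (V) and (H), let $\alpha\ne0$ be a linear form. Choose $\mathsf a$ with $\alpha\circ\mathsf a=-\alpha$, whose only nonzero eigenvalues are the simple eigenvalues $\pm1$. Consider the potential
$$
\beta(x)=\rho^2F(\alpha(x)/\rho)\,\zeta(U^{-1}x/\rho_0)\,\beta_0.
$$
Here $F$ lies in a bounded subset of $C_c^\infty(\R)$, the form $\beta_0$ is constant, and $\zeta\in C_c^\infty(\R^n)$ equals $1$ on a large ball. We have
$$
U^*\beta=\rho^2F(\alpha(x)/\rho_0)\,\zeta(x/\rho_0)\,U^*\beta_0,\qquad |U^*\beta_0|=O(\rho_0/\rho).
$$
This is the potential of a bump of scale $\rho_0$, so $B\beta$ has cost at most $c(1)$. Since $\|U^{-1}\|/\rho_0=O(1/\rho)$, the field $B\beta$ is $\rho$-bounded. In the coordinates $y=x/\rho$, it is supported in a slab $|\alpha(y)|\le C$. On a ball as large as we wish, it equals
$$
F'(\alpha(y))\,w,\qquad\text{where }i_w\omega=\alpha\wedge\beta_0.
$$

\noindent\textbf{3. Bumps with vanishing moments.}
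Take $n$ such fields $W_1,\dots,W_n$, whose linear forms $y_1,\dots,y_n$ are independent. The bracket $[\dots[[W_1,W_2],W_3],\dots,W_n]$ is supported in the intersection of the slabs, where we may assume that all cut-off functions equal $1$. By Lemma~\ref{lem:ops}, it has cost at most $c(1)$.

In case (V), choose $W_i=F_i'(y_i)\p_{i+1}$, with indices modulo $n$. In case (H), choose the Hamiltonians $F_i(y_i)$, where $\{y_i,y_{i+1}\}=1$ for $i<n$ and $\{y_i,y_j\}=0$ for $|i-j|>1$. Such linear coordinates exist, because this skew matrix is nondegenerate for even $n$. In both cases, a direct computation shows that the bracket has the potential
$$
F_1'F_2''\cdots F_{n-1}''F_n'\,\beta_1=(\p_1\p_2^2\cdots\p_{n-1}^2\p_n\phi)\,\beta_1,\qquad\phi=F_1(y_1)\cdots F_n(y_n),
$$
where $\beta_1$ is a nonzero constant form.

Any $\phi$ in a bounded subset of $C_c^\infty(\R^n)$ is a rapidly convergent series of such products: expand it in a Fourier series on a large cube, and multiply by a product of cut-off functions. Sharing each coefficient equally among the $n$ factors keeps the $F_i$ in a bounded set. The tail after $\lambda^a$ terms is smaller than any power of $1/\lambda$, for every $a>0$. By Lemma~\ref{lem:ops}, the cost is still at most $c(1)$ for these general $\phi$.

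Now consider the space of all operators $\phi\mapsto B\big(\sum_{|\nu|=2n-2}\p^\nu\phi\,\beta_\nu\big)$, with constant forms $\beta_\nu$. In case (H), it is the irreducible representation $S^{2n-2}\R^n$ of the symplectic group. In case (V), it is the kernel of the multiplication map $S^{2n-1}\R^n\otimes\R^n\to S^{2n}\R^n$, which is irreducible under $SL_n(\R)$. So this space is spanned by finitely many linear transforms of the operator found above.

A compactly supported smooth function whose moments of order less than $2n-2$ vanish is a sum $\sum_{|\nu|=2n-2}\p^\nu\phi_\nu$, with compactly supported $\phi_\nu$ and uniform bounds. Therefore bumps of scale $\rho$ whose potentials have these vanishing moments have cost at most $c(1)$.

\medskip\noindent\textbf{4. General bumps.}
Let $\theta\in C_c^\infty(\R^n)$ have integral $1$ and zero moments of orders $1,\dots,2n-2$, and let $\theta_t=t^{-n}\theta(\cdot/t)$. Given the potential $\beta$ of a bump of scale $\rho$, set $\beta^0=\beta$ and $\beta^i=\theta_{2^i\rho}*\beta$ for $i\ge1$. Choose $J$ with $\rho_0\le2^J\rho<2\rho_0$. Then
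$$
\beta=\beta^J+\sum_{i<J}(\beta^i-\beta^{i+1}).
$$
The first term defines a bump of scale $\rho_0$. The others define bumps of scales $2^i\rho$ with vanishing moments. All these fields are $\rho$-bounded, and $J=O(\log\lambda)$. By Lemma~\ref{lem:ops}, $B\beta$ has cost at most $c(1)$. Hence $c(3/2)\le c(1)$.
\end{proof}

\subsection{The upper bound}

Let $\lambda^{-1}\le\rho\le1$. Apply a partition of unity at scale $\rho$ to the potential of a $\rho$-bounded field. This writes the field as a sum of a bounded number of $\rho$-bounded fields, each of which is a sum of $O(\lambda^n)$ bumps with disjoint supports. The flow of such a sum is the product of the flows of the bumps. By Proposition~\ref{prop:bumps} and Lemma~\ref{lem:ops}, $\rho$-bounded fields have cost at most $n$. Formula (c), with $h$ of order $\lambda^{-\eta}$, extends this to time-one maps of $\rho$-bounded time-varying fields.

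Let $P\in\mathcal B_r$ be generated by $V_t$. Set $V_t^j=\varphi(2^{-j}\Lambda)V_t\in\g$, where $\varphi\in C_c^\infty(\R)$ equals $1$ near $0$, and let $P^j_t$ be the flow of $V_t^j$. The standard Littlewood--Paley estimates give
$$
\|V^j_t-V_t\|_m\le C2^{-j(r-m)},\qquad\|V_t^j\|_k\le C_k2^{j\max(k-r,0)},
$$
and $V_t^j-V_t^{j-1}=B\beta_t^j$ with $\|\beta^j_t\|_k\le C_k2^{j(k-r-b)}$. Since $r\ge m+1$, Gronwall's lemma gives $d_m(P_1^j,P)\le C2^{-j(r-m)}$. Since $\|V^j_t\|_1\le C$, it also bounds the $C^k$-norms of $(P_t^j)^{\pm1}$ by $C_k2^{j(k-1)}$ for $k\ge1$.

By the variation formula, $P_1^j=P_1^{j-1}Q^j$, where $Q^j$ is the time-one map of the field $B\big((P^{j-1}_t)^*\beta_t^j\big)$. The estimates above show that this field is $2^{-j}$-bounded. Let $J=\lfloor\log_2\lambda\rfloor$. The product $P_1^J=P_1^0Q^1\cdots Q^J$ has moderate partial products, so it has cost at most $n$. Taking $\lambda=C\e^{-1/(r-m)}$ completes the proof. \qed

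\section{Proof of Theorems~\ref{th:SK} and \ref{th:open}}

The main step is to construct short words that imitate given flows for arbitrarily small times.

We fix fields $X_1,\dots,X_q\in\g$ that span every tangent space and satisfy $\|[X_1,X_2]\|_0=1/2$. Any finite subset of $\g$ can be included in such a list. We also fix an integer $r\ge3$ and a small $\kappa\in(0,\kappa_0/2)$.

\begin{definition}
A $\tau$-frame is a tuple $a=(a_1,\dots,a_q)\in\G^q$ such that $\|v_{a_i}-\tau X_i\|_r<\kappa\tau$ for all $i$. We set $|a|_k=\max_i|a_i|_k$.
\end{definition}

\subsection{Smoothing by conjugations}

\begin{lemma}\label{lem:smooth}
Let $C_1=8(q+1)$. For every $k\ge r$ there is $\gamma\in(0,1/100)$ such that the following holds for every $\theta>0$ and every sufficiently large $\mu_0$. Let $\mu\ge\mu_0$. Suppose that, for each $t\in[\mu^{-4},\mu_0^{-4}]$, we are given a $t$-frame $a(t)$ with $|a(t)|_{k+6}\le t^{1-\gamma}$. Then there are $h_1,\dots,h_N$, with $N\le\mu^{C_1}$, such that:
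\begin{itemize}
\item[(i)] each $h_\nu$ is a product of at most $\mu^{C_1}$ members of these frames, whose norms $|\cdot|_{k+6}$ have sum at most $\theta$;
\item[(ii)] the operator $A=\frac1N\sum_\nu h_{\nu*}$ satisfies $\|AV\|_k\le2\mu_0$ whenever $\|V\|_0\le1$ and $\|V\|_{k+1}\le\mu$.
\end{itemize}
\end{lemma}

The bound in (ii) does not depend on $\mu$. For small $\theta$, property (i) together with \eqref{eq:tame} and \eqref{eq:push} gives
\begin{equation}\label{eq:near}
\|AV-V\|_j\le C_k\theta\|V\|_{j+1},\qquad j\le k.
\end{equation}

\begin{proof}
We first use a single frame $a=a(t)$, with $t=\mu^{-4}$. Let $Y_i=v_{a_i}/t$ and $\rho=t^{2\gamma}$, so that $\rho\|Y_i\|_{k+6}\le t^\gamma$. Let $\Phi_u$ and $\Sigma$ be as in \eqref{eq:Sigma}. If $\gamma$ is small in terms of $k$, Lemma~\ref{lem:aver} gives
\begin{equation}\label{eq:s1}
\|\Sigma V\|_{k+1}\le C\mu^{1/4}\|V\|_0.
\end{equation}

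Put $a^u=a_1^{n_1}\cdots a_q^{n_q}$, where $n_i=\lfloor\rho u_i/t\rfloor$. This product has at most $q\rho/t$ factors, and their norms $|\cdot|_{k+6}$ have sum at most $qt^\gamma$. By \eqref{eq:sum}, $|e^{-tY_i}a_i|_{k+2}\le Ct^{2-2\gamma}$. Substitution, together with the rounding of the times, gives $|\Phi_u^{-1}a^u|_{k+1}\le Ct^{1-\gamma}$.

The tuple $(n_i)$ takes at most $t^{-q}$ values. Round their probabilities, for the density $\chi$, to multiples of $1/\lfloor t^{-q-1}\rfloor$ with sum $1$. The total change is $O(t)$. We obtain a uniform average $A_\mu$ of $\lfloor t^{-q-1}\rfloor$ operators $a^u_*$, with repetitions. By \eqref{eq:push}, for large $\mu$,
\begin{equation}\label{eq:s2}
\|A_\mu V-\Sigma V\|_k\le\mu^{-3}\|V\|_{k+1},\qquad\|A_\mu V\|_k\le C\|V\|_k.
\end{equation}

Let $\mathcal V(\mu)$ be the set of sums $V'+V''$ with $\|V'\|_{k+1}\le\mu$ and $\|V''\|_k\le1/\mu$. Let $V\in\mathcal V(\mu)$ and $\|V\|_0\le2$. Then
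$$
A_\mu V=\Sigma V'+\big((A_\mu-\Sigma)V'+A_\mu V''\big).
$$
By \eqref{eq:s1}, the first term is $O(\mu^{1/4})$ in $C^{k+1}$. By \eqref{eq:s2}, the second is $O(1/\mu)$ in $C^k$. So $A_\mu V\in\mathcal V(\mu^{1/2})$ if $\mu_0$ is large.

Now apply $A_\mu,A_{\mu^{1/2}},A_{\mu^{1/4}},\dots$ in turn, as long as the index is at least $\mu_0$, and let $A$ be the composition. It is a uniform average of at most $\mu^{4(q+1)(1+1/2+\cdots)}=\mu^{C_1}$ operators $h_{\nu*}$. The sum of $qt^\gamma$ over all the stages tends to $0$ as $\mu_0\to\infty$, uniformly in $\mu$. This gives (i). It also shows that the $C^0$-norm stays below $2$ at every stage, for $V$ as in (ii). Hence $AV\in\mathcal V(\mu')$ for some $\mu'\in[1,\mu_0)$, which gives (ii).
\end{proof}

\subsection{Frames at all scales}

\begin{prop}\label{prop:frames}
Let $0<\eta<1/20$. There are an integer $R$ and finitely many nonempty $C^R$-open sets $\mathcal U_i\subset\G$ with the following property. For any choice of $s_i\in\mathcal U_i$ and every small $\tau$, there is a $\tau$-frame $a(\tau)$ whose members are words in the $s_i$. Their lengths, their distortions $D_r$, and the norms $|a(\tau)|_k$ for every fixed $k$, are $O(\tau^{-12\eta})$.
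\end{prop}

\begin{proof}
\textbf{1. Choice of constants.}
Take $\gamma$ from Lemma~\ref{lem:smooth} for $k=r+1$, and let $\gamma'=\min(\gamma,\eta/(4C_1))$. Call a $t$-frame \emph{regular} if $|a|_R<1/t$. We choose $R\ge r+7$ so large that, by interpolation between $C^r$ and $C^R$, every regular $t$-frame with small $t$ satisfies
\begin{equation}\label{eq:reg}
|a|_{r+7}\le t^{1-\gamma'}.
\end{equation}
Next we fix a small $\theta$. Then we fix $\mu_0$ so large that Lemma~\ref{lem:smooth} applies and that, for $t\le\tau_0:=\mu_0^{-4}$, estimate \eqref{eq:reg} holds and $(e^{tX_1},\dots,e^{tX_q})$ is a regular $t$-frame.

The set
$$
\mathcal W=\{W\in\g\mid\|W\|_{r+1}\le2\mu_0,\ \|W\|_0\ge1/4\}
$$
has compact closure in $C^r$, and this closure does not contain $0$. By Lemma~\ref{lem:irr} and compactness, there are finitely many $f_j\in\G$ and a constant $C$ such that, for all $W\in\mathcal W$ and all $i$,
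\begin{equation}\label{eq:cyclic}
\Big\|\sum_jc_{ij}f_{j*}W-X_i\Big\|_r<\kappa/2\qquad\text{for some }|c_{ij}|\le C.
\end{equation}
We can arrange this with a margin. By \eqref{eq:push}, it then remains true when each $f_j$ is replaced by any element of a small $C^R$-ball around it. These balls are the first of the sets $\mathcal U_i$. We keep the notation $f_j$ for the elements chosen in them.

A small $\tau_1<\tau_0$ is chosen last. Being a regular $t$-frame is an open condition in $t$ and in $C^R$. So finitely many further sets $\mathcal U_i$ provide regular $t$-frames for all $t\in[\tau_1,\tau_0]$. We will show that, for $\tau<\tau_1$, regular frames at all scales in $[\tau^{2/3},\tau_0]$ yield a regular $\tau$-frame. By induction, this gives frames at all scales. Constants in the rest of the proof do not depend on $\tau_1$ unless stated otherwise.

\medskip\noindent\textbf{2. A commutator and its average.}
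Let $t=\tau^{1/2+\eta}$ and $a=a(t)$, and put
$$
z=a_2^{-1}a_1^{-1}a_2a_1,\qquad V=\hat v_z/t^2\in\g,\qquad\mu=\tau^{-2\gamma'}.
$$
By \eqref{eq:comm}, \eqref{eq:exact} and \eqref{eq:reg}, for small $\tau$,
$$
|z|_{r+5}\le Ct^{2-2\gamma'}\le t^2\mu,\qquad\|V\|_{r+2}\le\mu,\qquad\|V-[X_1,X_2]\|_1\le C\kappa.
$$
The last constant depends only on $X_1,X_2$. As $\kappa$ is small, $2/5\le\|V\|_0\le1$. Since $\mu^{-4}\ge\tau^{2/3}$, the frames required in Lemma~\ref{lem:smooth} are available. We obtain $h_1,\dots,h_N$, with $N\le\mu^{C_1}\le\tau^{-\eta/2}$. By (ii) and \eqref{eq:near}, and because $\theta$ is small, $W=AV$ belongs to $\mathcal W$.

\medskip\noindent\textbf{3. The new frame.}
With $c_{ij}$ from \eqref{eq:cyclic}, we define
$$
a_i(\tau)=\prod_j\prod_{\nu=1}^N(f_jh_\nu)\,z^{n_{ij}}\,(f_jh_\nu)^{-1},\qquad n_{ij}=\Big\lfloor\frac{c_{ij}\tau}{Nt^2}\Big\rfloor.
$$
This is a product of $O(\tau^{-2\eta})$ conjugates of $z^{\pm1}$. The conjugating maps are bounded in $C^{r+3}$, together with their inverses. The norms $|z|_{r+1}$ of all these copies of $z$ have sum $O(\tau\mu)$. By Lemma~\ref{lem:lin} and \eqref{eq:exact}, we have in $C^r$
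$$
v_{a_i(\tau)}=Nt^2\sum_jn_{ij}f_{j*}W+O(\tau^2\mu^2)=\tau\sum_jc_{ij}f_{j*}W+O(\tau^{1+\eta}).
$$
So $a(\tau)$ is a $\tau$-frame if $\tau_1$ is small.

\medskip\noindent\textbf{4. High norms, length and distortion.}
For $k\ge1$, let $H_k(t)=1+\sup_{t\le t'\le\tau_0}|a(t')|_k$, and write $H=H_k(\tau^{2/3})$. By \eqref{eq:tame} and Lemma~\ref{lem:smooth}(i), $|z|_k\le C_kH$ and $|h_\nu|_k\le C_k\tau^{-\eta}H$. By the tame estimates, each conjugate of $z^{\pm1}$ in Step 3 has norm $|\cdot|_k$ at most $C_k\tau^{-\eta}H$. The norms $|\cdot|_1$ of these conjugates have sum $O(\tau\mu)$. Applying \eqref{eq:tame} again, we get
\begin{equation}\label{eq:rec}
|a(\tau)|_k\le C_k\tau^{-3\eta}H_k(\tau^{2/3}).
\end{equation}
The constant depends on the $C^k$-norms of the $f_j$, so for $k=R$ it is uniform over the chosen balls. Thus $|a(\tau)|_R\le2C_R\tau^{-3\eta-2/3}<1/\tau$ if $\tau_1$ is small. The new frame is regular, and the induction is complete.

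For every $k$, the function $H_k$ is finite at $\tau_1$, and hence everywhere by \eqref{eq:rec}. Since $3\eta+\frac23\cdot12\eta<12\eta$, the same recursion gives $H_k(\tau)=O(\tau^{-12\eta})$, with a constant that depends on all the data. The lengths satisfy the same recursion, by counting letters. So do the distortions $D_r$. Indeed, $a_i(\tau)$ is a concatenation of blocks, each equal to some $f_j^{\pm1}$ or to a member of an earlier frame or its inverse, and $N_r$ is bounded on the products of initial sequences of blocks.
\end{proof}

\subsection{Proof of Theorem~\ref{th:SK}}

\begin{lemma}\label{lem:step}
Let $S$ generate a dense subgroup of $\G$. For all $m\ge1$ and $\sigma\ge3/4$ there is $k\geq m$ such that the following holds for small $\delta$. If $Q\in\G$ and $|Q|_k\le\delta^\sigma$, then there is a word $w$ in $S$ with
$$
|w^{-1}Q|_m\le\delta^{\sigma+1/2},\qquad\ell(w)\le1/\delta,\qquad D_m(w)\le1/\delta.
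$$
\end{lemma}

\begin{proof}
Let $\eta>0$ be small in terms of $m$, and let $j=\lceil\eta\log(1/\delta)\rceil$. In Lemma~\ref{lem:tree}, choose $s\ge m+n+3$ so large that $(L_m2^{-s})^j\le\delta$ for all $\delta<1$. Choose the $g_i'$ among the words in $S$. The number of multi-indices $|I|<j$ and the numbers $N_{m+3}(g'_I)$ are $O(\delta^{-C\eta})$. Here and below, the constant $C$ in an exponent depends on $m$, but not on $s$ or $\eta$.

Let $k=r=s+2$, include the fields $Z_l$ among the $X_i$, and take $\kappa$ small. Let $\tau=\delta^{\sigma+2/3}$. By density, each set $\mathcal U_i$ of Proposition~\ref{prop:frames} contains a word in $S$. That proposition, applied with a small enough exponent, gives a $\tau$-frame made of words in $S$ whose lengths and distortions $D_r$ are $O(\delta^{-\eta})$. Let $a_l$ be the member corresponding to $Z_l$. By \eqref{eq:exact}, the fields $Z'_l=\hat v_{a_l}/\tau$ are admissible in Lemma~\ref{lem:tree}.

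Expand $Y=\hat v_Q$ by \eqref{eq:tree}. Then $c_{I,l}=O(\delta^\sigma)$ and $\|R_j\|_m=O(\delta^{\sigma+1})$. Put
$$
w=\prod_{|I|<j}\prod_lg'_I\,a_l^{\lfloor c_{I,l}/\tau\rfloor}\,{g'_I}^{-1}.
$$
The norms $|\cdot|_{m+1}$ of all the copies of the $a_l$ have sum $O(\delta^{\sigma-C\eta})$. We apply Lemma~\ref{lem:lin} to $w^{-1}Q$. The linear terms cancel, except for $R_j$, the rounding errors and the errors in \eqref{eq:exact}. Thus
$$
|w^{-1}Q|_m=O\big(\delta^{\sigma+1}+\delta^{\sigma+2/3-C\eta}+\delta^{2\sigma-C\eta}\big).
$$
Moreover, $\ell(w)=O(\delta^{-2/3-C\eta})$ and $D_m(w)=O(\delta^{-C\eta})$. Since $2\sigma\ge\sigma+3/4$, the lemma follows for small $\eta$.
\end{proof}

We may assume that $m\ge1$ in Theorem~\ref{th:SK}. Let $N$ be a large integer and $\delta=1/N$. Cutting the time interval into $N$ equal parts, we write $P\in\mathcal K$ as $P_1\cdots P_N$. The partial products lie in a bounded set, and for each fixed $k$ we have $|P_i|_k\le C_k\delta\le\delta^{3/4}$ when $N$ is large.

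Fix an integer $A$. Apply Lemma~\ref{lem:step} to $P_i$, then to the remaining error, and so on, $2A$ times, with $\sigma=3/4,5/4,\dots$. The orders of the norms are chosen backwards, starting from $m+1$ at the last step. We obtain words $w_i$ of length and distortion $O(N)$ with $|w_i^{-1}P_i|_{m+1}\le N^{-A}$. By substitution, $w=w_1\cdots w_N$ satisfies
$$
d_m(w,P)=O(N^{1-A}),\qquad\ell(w)=O(N^2),\qquad D_m(w)=O(N).
$$
As $A$ is arbitrary, this proves the theorem. \qed

\subsection{Proof of Theorem~\ref{th:open}}

In Lemma~\ref{lem:tree}, fix $s\ge\max(s_0,n)$ with $L_02^{-s}<1$. Include the $Z_l$ among the $X_i$, let $r=s+1$, and take $\kappa$ so small that perturbations of the $Z_l$ of size $2\kappa$ in $C^s$ are admissible. Our open sets are those of Proposition~\ref{prop:frames} for $\eta=1/24$, together with admissible neighborhoods of $g_1,\dots,g_K$. Let $\Gamma$ be a subgroup that meets all of them. We show that $\Gamma$ is $C^m$-dense for every $m\ge r$.

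The group $\Gamma$ contains frames $a(\tau)$ for all small $\tau$. They satisfy $|a(\tau)|_0=O(\tau)$ and $|a(\tau)|_l=O(1/\tau)$ for every $l$. By interpolation,
$$
|a(\tau)|_l\le\tau^{1-o(1)}\qquad\text{for every }l.
$$
So Lemma~\ref{lem:smooth} applies with $k=m+12$, any small $\theta$ and a large $\mu_0$. We use it with $\mu=\tau^{-1/(4C_1)}$, for a fixed multiple of the field $V=v_{a_i(\tau)}/\tau$. Let
$$
w_i=\prod_{\nu=1}^Nh_\nu a_i(\tau)h_\nu^{-1}\in\Gamma.
$$
Since $N\tau\le\tau^{3/4}$, Lemma~\ref{lem:lin} gives $v_{w_i}/(N\tau)=AV+o(1)$ in $C^k$. These fields are bounded in $C^k$. Along a sequence $\tau\to0$, they converge in $C^{k-1}$ to fields $Y_i$. We have $Y_i\in\g^s$ by \eqref{eq:exact}, and $\|Y_i-X_i\|_s\le2\kappa$ by \eqref{eq:near}.

By \eqref{eq:sum} and substitution, $w_i^{\lfloor u/(N\tau)\rfloor}\to e^{uY_i}$ in $C^{m+8}$ for every real $u$. So the flows of the $Y_i$ lie in the closure $\ov\Gamma$ of $\Gamma$ in the group of $C^{m+8}$-diffeomorphisms. Let
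$$
\mathcal I=\mathrm{span}\{h_*Y_i\mid h\in\ov\Gamma,\ 1\le i\le q\}.
$$
By Lemma~\ref{lem:tree}, every $X\in\g$ is a $C^0$-limit of fields of $\mathcal I$. Let $\Sigma$ be the operator \eqref{eq:Sigma} built from the $Y_i$, with small $\rho$. It maps $\mathcal I$ into its $C^{m+1}$-closure, and it is continuous from $C^0$ to $C^{m+1}$ by Lemma~\ref{lem:aver}. Hence $\Sigma X$ belongs to that closure. Letting $\rho\to0$, we see that $X$ does too.

By Trotter's formula, the flows of the fields of $\mathcal I$ are $C^m$-limits of elements of $\Gamma$. The same is then true for the flows of all $X\in\g$, and these generate a dense subgroup of $\G$. Thus $\Gamma$ is $C^m$-dense for every $m$.

Statements (i) and (iii) follow, because a $C^R$-dense subgroup meets each of our finitely many open sets. Statement (ii) follows because a word depends continuously on its letters. \qed

\end{document}
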